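\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{proposition}[theo]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{example}[theo]{Example}

\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{On arc-transitive groups with infinite vertex-stabilisers}
\author{Claude}
\date{Autonomous unpublished manuscript}

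\subjclass[2020]{Primary 20E08; Secondary 20B27, 22D05, 05E18}

\keywords{arc-transitive graphs, local action, graph-restrictive group, boundary-2-transitive group, simple locally compact group}

\begin{abstract}
A transitive permutation group $L$ of degree $d$ is graph-restrictive when, up to conjugacy, only finitely many discrete vertex-transitive groups of automorphisms of the $d$-valent tree have local action $L$. We consider the corresponding classification problem for closed groups, whose vertex-stabilisers may be infinite. The closed, topologically simple groups acting $2$-transitively on the ends of the tree have been classified by Radu for almost all valencies, and there they form a countable list.

Our main result is that no such list exists for the cubic tree, or for any tree of valency $d\geq 3$ such that $d$ or $d-1$ is a prime power: there are $2^{\aleph_0}$ pairwise non-isomorphic groups of this kind. For $d=q+1$, they can all be chosen to contain $\PSL(2,\FF_q(\!(t)\!))$. It follows that the countability in Radu's theorem on locally alternating groups holds precisely when $d\geq 6$.
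\end{abstract}

\maketitle

\section{Introduction}
Throughout, $T=T_d$ is the regular tree of finite valency $d\geq 3$, its vertex-set is $V$, and $T(v)$ is the neighbourhood of a vertex $v$. Groups act on the right, and $\Aut(T)$ carries the topology of pointwise convergence. A closed subgroup of $\Aut(T)$ has profinite vertex-stabilisers, and it is discrete if and only if these are finite.

By Tutte's theorem~\cite{Tutte,Tutte2}, a finite vertex-stabiliser in an arc-transitive group of automorphisms of a connected cubic graph has order at most $48$. On the cubic tree, this leads to the seven discrete arc-transitive groups of Djokovi\'c and Miller~\cite{DM} and, for edge-transitive groups, to the fifteen amalgams of Goldschmidt~\cite{Gold}. For larger valencies, the relevant parameter is the local action.

\begin{definition}
Let $L$ be a permutation group of degree $d$. A subgroup $G$ of $\Aut(T_d)$ is \emph{locally-$L$} if it is transitive on $V$ and the group induced by $G_v$ on $T(v)$ is permutation isomorphic to $L$.
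\end{definition}

By standard covering theory, a transitive group $L$ is \emph{graph-restrictive} in the sense of~\cite{PSV,Verret} if and only if the discrete locally-$L$ groups fall into finitely many conjugacy classes. Poto\v{c}nik, Spiga and Verret~\cite{PSV} proved that such a group is semiprimitive and conjectured the converse, extending the conjecture of Weiss~\cite{Weiss} on primitive groups.

This paper is about the other half of the classification problem, in which the stabilisers are infinite. On the cubic tree, Tutte's argument shows that an arc-transitive group with infinite stabilisers is transitive on $n$-arcs for every $n$. It thus has the following property.

\begin{definition}
A closed subgroup $G$ of $\Aut(T)$ is \emph{boundary-$2$-transitive} if, for every vertex $v$, the stabiliser $G_v$ is transitive on every sphere centred at $v$.
\end{definition}

This is equivalent to $G$ being $2$-transitive on the ends of $T$~\cite[Lemma~3.1.1]{BM}. Burger and Mozes showed that every such group is a compact extension of a topologically simple group with the same property, so the essential task is to find the simple ones. In a large range of cases, Radu~\cite{Radu} has done so, and has obtained a countable list. One might hope for a similar list for the cubic tree, which would complete the work of Tutte, Djokovi\'c, Miller and Goldschmidt. We prove that there is none.

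\begin{theo}\label{Theo:Main}
Let $d\geq 3$ and suppose that $d$ or $d-1$ is a prime power. Then $\Aut(T_d)$ has $2^{\aleph_0}$ closed, topologically simple, boundary-$2$-transitive subgroups, no two of which are isomorphic as topological groups. In particular, this holds for the cubic tree.
\end{theo}

We do not address the conjectures on discrete groups mentioned above. What Theorem~\ref{Theo:Main} shows is that the finiteness they predict is not even replaced by countability when stabilisers are allowed to be infinite, already for the graph-restrictive group $\Sym(3)$.

Section~\ref{Sec:Summary} recalls what was known and states our results in full, and Section~\ref{Sec:Examples} illustrates them. The proofs occupy the remaining four sections.

\section{Summary}\label{Sec:Summary}
For a closed subgroup $H$ of $\Aut(T)$, let $H^{(\infty)}$ be the intersection of the open subgroups of finite index in $H$. The structure theorem alluded to above is the following.

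\begin{theo}\label{Theo:BM}\cite[Propositions 1.2.1 and 3.1.2]{BM}
If $H$ is boundary-$2$-transitive, then $H^{(\infty)}$ is topologically simple and boundary-$2$-transitive, and $H/H^{(\infty)}$ is compact.
\end{theo}

The known simple examples come from rank one algebraic groups over local fields, from Kac--Moody groups of rank two, from the universal groups of Burger and Mozes~\cite{BM} and from the $k$-closures of Banks, Elder and Willis~\cite{BEW}. Each of these sources gives countably many groups. So does the main classification theorem in the subject.

\begin{theo}\label{Theo:Radu}\cite{Radu}
Let $d\geq 6$. The boundary-$2$-transitive subgroups of $\Aut(T_d)$ whose local action at every vertex contains $\Alt(d)$ fall into countably many conjugacy classes.
\end{theo}

For a set of integers $d$ of density one, every $2$-transitive group of degree $d$ contains $\Alt(d)$, and hence Theorem~\ref{Theo:Radu} accounts for all boundary-$2$-transitive groups on $T_d$. Radu also showed by an example that his explicit list does not extend to smaller valencies. In general, Caprace and Radu~\cite{CR} proved that the isomorphism classes of simple boundary-$2$-transitive groups on a given tree form a compact Hausdorff space.

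Two uncountable families should be mentioned. Smith~\cite{Smith} constructed $2^{\aleph_0}$ non-discrete, compactly generated, simple locally compact groups, using trees that are not locally finite. Tits~\cite{Tits} described uncountably many Moufang twin trees of valency three; we know of no proof that the closures of the associated groups are distinct. As far as we are aware, no locally finite tree was known to carry uncountably many non-isomorphic simple boundary-$2$-transitive groups.

We now turn to our results. Recall that a subgroup of a group $H$ is \emph{core-free} if it contains no non-trivial normal subgroup of $H$.

\begin{theo}\label{Theo:Local}
Let $L$ be a transitive permutation group of degree $d\geq 3$ satisfying one of the following:
\begin{enumerate}
\item[(a)] $L$ is not $2$-transitive and its point-stabilisers are not perfect;
\item[(b)] $L$ is $2$-transitive and has a normal subgroup of prime index which is not $2$-transitive;
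\item[(c)] $L=\PSL(2,q)$ in its natural action of degree $q+1$.
\end{enumerate}
Then there is a family $(H_x)_{x\in[0,1]}$ of pairwise non-conjugate, closed, locally-$L$ subgroups of $\Aut(T_d)$ such that $H_y$ is a core-free subgroup of $H_x$ whenever $x<y$. In cases {\rm(b)} and {\rm(c)}, every $H_x$ is boundary-$2$-transitive. In case {\rm(c)}, every $H_x$ contains $\PSL(2,\FF_q(\!(t)\!))$.
\end{theo}

It is the core-freeness that allows us to separate the simple normal subgroups.

\begin{theo}\label{Theo:Simple}
In cases {\rm(b)} and {\rm(c)} of Theorem~$\ref{Theo:Local}$, the groups $H_x^{(\infty)}$ form a strictly decreasing chain of topologically simple, boundary-$2$-transitive groups, no two of which are isomorphic as topological groups. In case {\rm(c)}, they all contain $\PSL(2,\FF_q(\!(t)\!))$.
\end{theo}

If $d\geq 3$ is a prime power, then $\AGL(1,d)$ satisfies~(b), so Theorem~\ref{Theo:Main} follows from Theorem~\ref{Theo:Simple}. For $q=2,3,4$, the group $\PSL(2,q)$ is $\Sym(3)$, $\Alt(4)$, $\Alt(5)$, respectively. Together with Theorem~\ref{Theo:Radu}, this gives the exact range in which countability holds.

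\begin{cor}
Let $d\geq 3$. The topologically simple boundary-$2$-transitive subgroups of $\Aut(T_d)$ whose local action at every vertex contains $\Alt(d)$ fall into countably many conjugacy classes if and only if $d\geq 6$.
\end{cor}

The groups in Theorem~\ref{Theo:Simple} act properly and cocompactly on $T$, and so they are compactly presented. By a recent theorem of Houdayer and Morando~\cite{HM}, they are also of type~I.

All three cases of Theorem~\ref{Theo:Local} come from one criterion, for which we need some notation. Let $F$ be a finite field, let $F^V$ be the space of all functions $V\to F$, and let $\cM$ be the subspace of finitely supported functions. We regard $\cM$ as the permutation module with basis $(\delta_v)_{v\in V}$, so that $\delta_v^g=\delta_{v^g}$. The pairing $\langle f,s\rangle=\sum_v f(v)s(v)$ identifies $F^V$ with the dual of $\cM$. A function $s\in F^V$ is \emph{balanced} if $\sum_{w\in T(v)}s(w)=0$ for every $v$.

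A \emph{cocycle} of a group $G\leq\Aut(T)$ is a map $z\colon G\to F^V$, $g\mapsto z_g$, such that
\begin{equation}\label{Eq:Cocycle}
z_{gh}(v)=z_g(v)+z_h(v^g)\qquad (g,h\in G,\ v\in V)
\end{equation}
and such that $g\mapsto z_g(v)$ is locally constant for every $v$.

The sphere of radius $2$ centred at $v$ is the disjoint union of the $d$ sets $B(v,w)=T(w)\setminus\{v\}$ with $w\in T(v)$, which we call the \emph{branches} at $v$. Writing $\one_X$ for the characteristic function of $X$, we put
\[
N_v=\Bigl\{\sum_{w\in T(v)}a_w\one_{B(v,w)}\ \Big|\ a_w\in F,\ \sum_{w\in T(v)} a_w=0\Bigr\}.
\]

\begin{definition}\label{Def:Split}
A \emph{splitting system} for $G$ consists of a subspace $E_v$ of $\cM$, supported on the sphere of radius $2$ centred at $v$, and a non-zero linear map $\varepsilon_v\colon E_v\to F$, for each $v\in V$, such that
\begin{enumerate}
\item $E_v^g=E_{v^g}$ and $\varepsilon_{v^g}(f^g)=\varepsilon_v(f)$ for all $g\in G$ and $f\in E_v$;
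\item $N_v\leq\ker\varepsilon_v$;
\item no non-zero element of $E_v$ is supported on a single branch at $v$.
\end{enumerate}
\end{definition}

\begin{theo}\label{Theo:Criterion}
Let $G$ be a closed subgroup of $\Aut(T)$ having a splitting system, and a cocycle $z$ whose image contains every balanced function. Then $G$ has closed subgroups $H_x$, for $x\in[0,1]$, such that $H_y$ is a core-free subgroup of $H_x$ whenever $x<y$, and
\[
H_1=\{g\in G\mid z_g\text{ is balanced and orthogonal to every }E_v\}.
\]
\end{theo}

The point of the proof is that a splitting system forces $\cM$ to contain two copies of itself, one above the other. Two of its ingredients have precedents. Cutting out subgroups by linear conditions on the signs of local actions is the construction of Radu~\cite{Radu}, whose conditions are sums over spheres. The appearance of new invariant vectors in the cokernel of a Hecke operator is familiar from the mod~$p$ representation theory of $\GL(2,\KK)$, for local fields $\KK$ other than $\mathbb Q_p$; see~\cite{Schein,Schraen}. We use no results from that theory.

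\section{Examples and groups of small degree}\label{Sec:Examples}
The first example describes the mechanism in the case of most interest. Its assertions are special cases of what is proved in Sections~\ref{Sec:Criterion} and~\ref{Sec:Universal}.

\begin{example}
Colour the edges of the cubic tree with $\ZZ/3\ZZ$, so that every colour appears at every vertex. An automorphism $g$ permutes the colours at each vertex $v$; let $z_g(v)\in\FF_2$ be the parity of this permutation. For $s\in\FF_2^V$, let $(As)(v)$ be the sum of $s$ over the three neighbours of $v$. Let $(Ds)(v)$ be the sum of $s$ over the three vertices reached from $v$ by an edge of some colour $i$ followed by an edge of colour $i-1$.

The maps $g\mapsto z_g$ and $g\mapsto Az_g$ are surjective cocycles of $\Aut(T_3)$. The operator $D$ depends on the colouring, and $g\mapsto Dz_g$ is not a cocycle. However, it becomes a surjective cocycle on the subgroup defined by $Az_g=0$. We are then in a position to start again. At every step, we may either replace the current cocycle $z$ by $Az$, or impose the condition $Az=0$ and replace $z$ by $Dz$. Infinitely many such choices produce uncountably many groups.
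\end{example}

The second example explains why we insist on simple groups.

\begin{example}
The group of automorphisms of the local field $\KK=\FF_q(\!(t)\!)$ is compact, and it has a great many closed subgroups $C$, by a theorem of Camina~\cite{Camina}. Each of the groups $\PGL(2,\KK)\rtimes C$ is boundary-$2$-transitive on $T_{q+1}$. But all of them have the same simple normal subgroup, namely $\PSL(2,\KK)$.
\end{example}

Theorem~\ref{Theo:Local} applies to every non-regular soluble group of prime degree, and hence to many groups known to be graph-restrictive. It also applies to every non-regular transitive group of degree at most $5$ other than $\Sym(4)$ and $\Sym(5)$. Theorem~\ref{Theo:Main} covers all valencies from $3$ to $14$. We do not know whether the conclusion of Theorem~\ref{Theo:Simple} holds for every $2$-transitive group of degree at least $3$ with soluble point-stabilisers.

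\section{Proof of Theorem~\ref{Theo:Criterion}}\label{Sec:Criterion}
Let $G$, $z$ and $(E_v,\varepsilon_v)_{v\in V}$ be as in the theorem. Submodules of $\cM$ are always $G$-submodules. Let $A$ be the endomorphism of $\cM$ given by $A\delta_v=\one_{T(v)}$. The balanced functions are those orthogonal to $A\cM$. Since $A\delta_w=\one_{B(v,w)}+\delta_v$ for $w\in T(v)$, we have $N_v\leq A\cM$. Put
\[
\cE=A\cM+\sum_{v\in V}E_v .
\]

Our main tool is to evaluate an element of $\cE$ as far as possible from a given vertex. Choose a root $o\in V$. The \emph{height} $h(v)$ of a vertex is its distance from $o$, and we speak of parents and children in the usual way. Suppose that
\[
f=Aa+\sum_v f_v\qquad(a\in\cM,\ f_v\in E_v),
\]
where the sum is finite and at least one of $a$ and the $f_v$ is non-zero. The \emph{reach} of this expression is the largest of the numbers $h(w)+1$ with $a(w)\neq 0$ and $h(v)+2$ with $f_v\neq 0$. If the reach is $n$, and $u$ is a vertex of height $n$ with parent $w$ and grandparent $v$, then
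\begin{equation}\label{Eq:Top}
f(u)=a(w)+f_v(u),
\end{equation}
the last term being absent if $n=1$. Indeed, $w$ is the only neighbour of $u$ of height at most $n-1$, and $v$ is the only vertex at distance $2$ from $u$ of height at most $n-2$.

\begin{lemma}\label{Lem:Top}
The map $A$ is injective. Moreover, if $Aa+\sum_vf_v=0$ with $a\in\cM$ and $f_v\in E_v$, then $f_v\in N_v$ for every $v$.
\end{lemma}
\begin{proof}
The first statement is immediate from~\eqref{Eq:Top}. Suppose that the second fails. As $N_v\leq A\cM$, we may absorb into $Aa$ those $f_v$ that lie in $N_v$. We may thus assume that each $f_v$ is either zero or outside $N_v$, and that some $f_v$ is non-zero. Let $n\geq 2$ be the reach.

Let $v$ have height $n-2$. By~\eqref{Eq:Top}, $f_v$ is constant on $B(v,w)$ for every child $w$ of $v$, and hence on at least $d-1$ of the branches at $v$. Some element of $N_v$ agrees with $f_v$ on $d-1$ branches. The difference lies in $E_v$ and is supported on a single branch, so it is zero. Therefore $f_v\in N_v$, which means that $f_v=0$. Now~\eqref{Eq:Top} gives $a(w)=0$ for every $w$ of height $n-1$. This contradicts the definition of $n$.
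\end{proof}

\begin{lemma}\label{Lem:Copy}
There is a surjective homomorphism of $G$-modules $\cE/A\cM\to\cM$.
\end{lemma}
\begin{proof}
Send $Aa+\sum_vf_v$ to $\sum_v\varepsilon_v(f_v)\delta_v$. This is well defined on $\cE$ by Lemma~\ref{Lem:Top} and Definition~\ref{Def:Split}(2), and it commutes with $G$ by Definition~\ref{Def:Split}(1). It vanishes on $A\cM$, and it is surjective because each $\varepsilon_v$ is non-zero.
\end{proof}

Call a pair $(M,M')$ of submodules of $\cM$ \emph{wide} if there are submodules $X$ and $Y$ with $M\leq X\leq Y\leq M'$ and $Y/X\cong\cM$.

\begin{lemma}\label{Lem:Chain}
There are submodules $M_x$, for $x\in[0,1]$, such that $M_0=A\cM$, $M_1=\cE$, and $(M_x,M_y)$ is wide whenever $x<y$.
\end{lemma}
\begin{proof}
We first show that a wide pair $(M,M')$ can be split into two wide pairs. Take $X$ and $Y$ as in the definition, and let $Z$ be the preimage in $Y$ of the submodule $A\cM$ of $\cM\cong Y/X$. Then $Z/X\cong A\cM\cong\cM$ by Lemma~\ref{Lem:Top}, so $(M,Z)$ is wide. Also, $Y/Z\cong\cM/A\cM$ has a section isomorphic to $\cM$ by Lemma~\ref{Lem:Copy}, so $(Z,M')$ is wide.

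The pair $(A\cM,\cE)$ is wide by Lemma~\ref{Lem:Copy}. By repeated splitting, we obtain submodules $M_r$ with the required properties for the dyadic rationals $r\in[0,1]$. For real $x$, let $M_x$ be the union of the $M_r$ with $r\leq x$. If $x<y$, there are dyadic rationals with $x<r<r'<y$, and then $M_x\leq M_r\leq M_{r'}\leq M_y$. Hence $(M_x,M_y)$ is wide.
\end{proof}

\noindent\textit{Proof of Theorem~$\ref{Theo:Criterion}$.}
By~\eqref{Eq:Cocycle}, we have $z_1=0$ and
\begin{equation}\label{Eq:Pair}
\langle f,z_{gh}\rangle=\langle f,z_g\rangle+\langle f^g,z_h\rangle\qquad(f\in\cM,\ g,h\in G).
\end{equation}
Since $M_x$ is $G$-invariant, it follows that
\[
H_x=\{g\in G\mid \langle f,z_g\rangle=0\text{ for all }f\in M_x\}
\]
is a closed subgroup of $G$. These groups decrease with $x$, and $H_1$ is as described. Every function orthogonal to $M_x$ is balanced, and so it is in the image of $z$. Thus $\{z_h\mid h\in H_x\}$ is the whole annihilator of $M_x$ in $F^V$. In particular, an element of $\cM$ that is orthogonal to $z_h$ for all $h\in H_x$ lies in $M_x$.

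Let $x<y$ and let $g$ belong to a normal subgroup of $H_x$ contained in $H_y$. Let $f\in M_y$ and $h\in H_x$, and put $g'=h^{-1}gh$. Both $g$ and $g'$ lie in $H_y$, and $f^h\in M_y$. Applying~\eqref{Eq:Pair} to $gh=hg'$, we obtain
\[
\langle f^g,z_h\rangle=\langle f,z_{gh}\rangle=\langle f,z_{hg'}\rangle=\langle f,z_h\rangle .
\]
As $h$ is arbitrary, $f^g-f\in M_x$. Hence $g$ acts trivially on $M_y/M_x$. Since $(M_x,M_y)$ is wide, $g$ acts trivially on $\cM$, and therefore $g=1$.\hfill\qedsymbol

\section{Subgroups of universal groups}\label{Sec:Universal}
In this section we construct the groups $H_x$ in cases~(a) and~(b) of Theorem~\ref{Theo:Local}. That they are pairwise non-conjugate will be shown in Section~\ref{Sec:Simple}.

Let $L$ act on $\Omega$. Fix a colouring $c$ of the edges of $T$ by $\Omega$ such that every colour appears once at every vertex. For $g\in\Aut(T)$ and $v\in V$, define $g_v\in\Sym(\Omega)$ by $c(e^g)=c(e)^{g_v}$ for the edges $e$ at $v$. Then $(gh)_v=g_vh_{v^g}$. The \emph{universal group} of Burger and Mozes~\cite[Section~3.2]{BM} is the closed locally-$L$ group
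\[
U=\{g\in\Aut(T)\mid g_v\in L\text{ for all }v\in V\}.
\]
A family $(l_v)$ of elements of $L$, indexed by the vertices of a subtree, is \emph{compatible} if $c(vw)^{l_v}=c(vw)^{l_w}$ for every edge $vw$ of the subtree. Given two vertices $o,o'$ and a compatible family indexed by $V$, there is a unique $g\in U$ with $o^g=o'$ and $g_v=l_v$ for all $v$.

In both cases, $F=\FF_p$ for a suitable prime $p$, and we use a function $\ell$ from the ordered pairs of distinct points of $\Omega$ to $F$ such that $\ell(\alpha,\,\cdot\,)$ is non-constant for every $\alpha\in\Omega$. Given $\ell$, put
\[
D_v=\sum_{w\in T(v)}\ \sum_{u\in B(v,w)}\ell\bigl(c(wv),c(wu)\bigr)\,\delta_u,
\qquad E_v=FD_v\oplus N_v,
\]
and let $\varepsilon_v(f)$ be the coefficient of $D_v$ in $f$. The function $D_v$ is non-constant on every branch at $v$, and an element of $N_v$ supported on one branch is zero. Hence conditions~(2) and~(3) of Definition~\ref{Def:Split} hold. Condition~(1) holds for a group $G$ provided that
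\begin{equation}\label{Eq:Equiv}
D_{v^g}-D_v^g\in N_{v^g}\qquad(v\in V,\ g\in G).
\end{equation}

\medskip
\noindent\textit{Construction in case~{\rm(a)}.}
Fix $\omega\in\Omega$ and a surjective homomorphism $\psi\colon L_\omega\to\FF_p$. Let $\ell$ be the characteristic function of an orbit of $L$ on ordered pairs of distinct points. Since $L$ is transitive but not $2$-transitive, each $\ell(\alpha,\,\cdot\,)$ is non-constant. Moreover, $D_{v^g}=D_v^g$ for all $g\in U$, so we have a splitting system for $G=U$.

For $\alpha\in\Omega$, choose $r_\alpha\in L$ mapping $\omega$ to $\alpha$, and put $\psi_\alpha(l)=\psi(r_\alpha\, l\,r_{\alpha^l}^{-1})$ for $l\in L$. Then $\psi_\alpha(ll')=\psi_\alpha(l)+\psi_{\alpha^l}(l')$, and therefore
\[
z_g(v)=\sum_{w\in T(v)}\psi_{c(vw)}(g_w)
\]
defines a cocycle of $U$. For any $\alpha,\beta\in\Omega$, the function $\psi_\alpha$ takes every value on the set of elements mapping $\alpha$ to $\beta$.

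Let $s\in F^V$, let $o$ be a root and let $l_o\in L$. We define a compatible family by induction on the height. Once $l_v$ is known, we choose the $l_w$ for the children $w$ of $v$, compatibly with $l_v$, so that $\sum_{w\in T(v)}\psi_{c(vw)}(l_w)=s(v)$. We obtain $g\in U$ with $z_g=s$, and with $o^g$ and $g_o$ arbitrarily prescribed. Hence Theorem~\ref{Theo:Criterion} applies. Taking $s=0$ shows that $H_1$ is locally-$L$, and so is every $H_x$, as $H_1\leq H_x\leq U$.\hfill\qedsymbol

\medskip
\noindent\textit{Construction in case~{\rm(b)}.}
Let $\chi\colon L\to\FF_p$ be a surjective homomorphism whose kernel $K$ is not $2$-transitive. As $K$ is a non-trivial normal subgroup of a $2$-transitive group, it is transitive. Thus, for any $\alpha,\beta\in\Omega$, the homomorphism $\chi$ takes every value on the set of elements mapping $\alpha$ to $\beta$. The formula $z_g(v)=\chi(g_v)$ defines a cocycle of $U$. Working outwards from a subtree, we obtain the following extension property.

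\begin{quote}
$(\ast)$ Let $(l_v)$ be a compatible family on a subtree $X$, let $o\in X$, let $o'\in V$, and let $s\in F^V$ satisfy $s(v)=\chi(l_v)$ for $v\in X$. Then there is $g\in U$ with $o^g=o'$, $z_g=s$ and $g_v=l_v$ for $v\in X$.
\end{quote}

Let $G$ be the set of $g\in U$ for which $z_g$ is balanced. This is a closed subgroup of $U$ and, by~$(\ast)$, $z$ maps $G$ onto the set of balanced functions.

Fix distinct $\alpha_0,\beta_0\in\Omega$. Since $K$ is not $2$-transitive, $KL_{\alpha_0\beta_0}\neq L$, and hence $L_{\alpha_0\beta_0}\leq K$. We may therefore define $\ell$ by $\ell(\alpha_0^l,\beta_0^l)=\chi(l)$. It satisfies
\[
\ell(\alpha^l,\beta^l)=\ell(\alpha,\beta)+\chi(l)\qquad(l\in L),
\]
and $\ell(\alpha,\,\cdot\,)$ is non-constant because $\chi(L_\alpha)=\FF_p$. For $g\in U$ and $u\in B(v,w)$, this identity with $l=g_w$ gives $D_{v^g}(u^g)=D_v(u)+z_g(w)$. In other words,
\[
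D_{v^g}-D_v^g=\sum_{w\in T(v)}z_g(w)\,\one_{B(v^g,w^g)}.
\]
If $g\in G$, then the coefficients on the right sum to zero, and~\eqref{Eq:Equiv} holds. So Theorem~\ref{Theo:Criterion} applies to $G$. It remains to show that $H_1$ is large.

\smallskip

\noindent\textsc{Claim. }No non-zero element of $\cE$ is supported on a path.

\smallskip

\noindent Suppose that $f\neq 0$ is such an element, and take one end of the path as the root. Write $f=Aa+\sum_vb(v)D_v$ with $a,b\in\cM$, and let $n$ be the reach. Assume first that $b(v)\neq 0$ for some $v$ of height $n-2$. By~\eqref{Eq:Top}, $f$ is non-constant on $B(v,w)$ for each of the children $w$ of $v$, of which there are at least two. Otherwise, $a(w)\neq 0$ for some $w$ of height $n-1$, and~\eqref{Eq:Top} shows that $f$ takes the value $a(w)$ at every child of $w$. In both cases, the support of $f$ has two vertices of height $n$, whereas the path has at most one.~$_\blacksquare$

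\smallskip

By the claim, every $F$-valued function on a path extends to an element of $F^V$ orthogonal to $\cE$. So, by~$(\ast)$, every compatible family on a path is realised by an element of $H_1$, with the image of the first vertex prescribed. For paths of length $0$, this says that $H_1$ is locally-$L$.

Now let $(v_0,\ldots,v_n)$ and $(v_0',\ldots,v_n')$ be two $n$-arcs. As $L$ is $2$-transitive, there is $l_{v_i}\in L$ mapping the colours of the edges of the first arc at $v_i$ to the corresponding colours at $v_i'$. This family is compatible, and hence some element of $H_1$ maps the first arc to the second. Since $H_1\leq H_x\leq U$, every $H_x$ is locally-$L$ and boundary-$2$-transitive.\hfill\qedsymbol

\section{Overgroups of $\PSL(2,\FF_q(\!(t)\!))$}\label{Sec:Projective}
We now construct the groups $H_x$ in case~(c). Let $F=\FF_q$, $\cO=F[\![t]\!]$ and $\KK=F(\!(t)\!)$. We identify $T=T_{q+1}$ with the tree of homothety classes of $\cO$-lattices in the space $\KK^2$ of row vectors~\cite[Section~II.1]{Serre}. Let $o$ and $o'$ be the classes of $\cO\oplus\cO$ and $\cO\oplus t\cO$. The sphere of radius $n$ centred at $o$ is the projective line over $\cO/t^n\cO$, and a matrix in $\SL(2,\cO)$ fixes it pointwise if and only if it is scalar modulo $t^n$.

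Let $P$ be the image in $\PGL(2,\KK)$ of the group of matrices whose determinant is a power of $t$. It contains $\PSL(2,\KK)$, it is transitive on $V$, and $P_o$ is the image of $\SL(2,\cO)$. Hence $P$ is locally-$\PSL(2,q)$ and transitive on $n$-arcs for every $n$. Let $G$ be the $3$-closure of $P$ in the sense of~\cite{BEW}. It consists of the $g\in\Aut(T)$ such that, for every $v\in V$, some $m_v\in P$ agrees with $g$ on the ball of radius $3$ centred at $v$. This is a closed locally-$\PSL(2,q)$ group containing $P$.

\begin{lemma}\label{Lem:Split}
The group $G$ has a splitting system.
\end{lemma}
\begin{proof}
The group $G_o$ acts on the sphere $\Sigma$ of radius $2$ centred at $o$ as $\SL(2,\cO/t^2\cO)$ does. Since $G$ is vertex-transitive, it suffices to find $E_o$ and $\varepsilon_o$ that are invariant under this group and satisfy conditions~(2) and~(3) of Definition~\ref{Def:Split}.

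A point of $\Sigma$ is represented by a vector $a+tb$ with $a,b\in F^2$ and $a\neq 0$. Put $y=\det(a,b)$. Multiplying the vector by a unit $\lambda+t\mu$ replaces $(a,y)$ by $(\lambda a,\lambda^2y)$. In this way, $\Sigma$ is identified with the set of pairs $(a,y)$ modulo these scalings. For fixed $a$, the coordinate $y$ is a bijection from a branch at $o$ to $F$.

The group $\SL(2,\cO/t^2\cO)$ is generated by $\SL(2,F)$ and the matrices $1+tX$, where $X=(x_{ij})$ has entries in $F$ and trace zero. The former act linearly on $a=(a_1,a_2)$ and fix $y$. The latter fix $a$ and add to $y$ the quantity
\[
\det(a,aX)=x_{12}a_1^2-2x_{11}a_1a_2-x_{21}a_2^2 ,
\]
which is the square of a linear form if $q$ is even. Put $e=2$ and $Y=y$ if $q$ is odd, and put $e=1$ and $Y=\sqrt y$ if $q$ is even. In both cases, the scalings are $(a,Y)\mapsto(\lambda a,\lambda^eY)$, and $1+tX$ adds to $Y$ a homogeneous polynomial of degree $e$ in $a$.

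Let $k=(q-1)/e$ and let $E_o$ be the space of functions
\[
f=\sum_{j=0}^kf_j(a)Y^j,
\]
where $f_j$ is a homogeneous polynomial of degree $q-1-ej$ over $F$. These functions are invariant under the scalings, so they are defined on $\Sigma$, and $E_o$ is invariant under $\SL(2,\cO/t^2\cO)$.

Suppose that $f$ vanishes on $q$ of the $q+1$ branches. Since $k<q$, every $f_j$ vanishes at $q$ points of the projective line over $F$. As $f_j$ has degree less than $q$, it is the zero polynomial. This proves condition~(3). It also shows that $f$ determines the $f_j$, so we may define $\varepsilon_o(f)$ to be the constant $f_k$. The map $\varepsilon_o$ is non-zero, and it is invariant under both kinds of generators.

Finally, the functions $f=f_0(a)$ are constant on the branches and form a space of dimension $q$. Since $0<q-1<2(q-1)$, we have $f_0(0)=0$ and $\sum_{a\in F^2}f_0(a)=0$. So the values of $f$ on the $q+1$ branches sum to zero, and this space is $N_o$. As $k\geq 1$, condition~(2) follows.
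\end{proof}

\begin{lemma}\label{Lem:Cocycle}
The group $G$ has a surjective cocycle $z\colon G\to F^V$ that vanishes on $P$.
\end{lemma}
\begin{proof}
For an arc $(v,w)$, let $J_{vw}$ be the group of elements of $P$ fixing every vertex within distance $2$ of $v$ or $w$. The group $J_{oo'}$ is represented by the matrices $m=(m_{ij})\in\SL(2,\cO)$ with
\[
m_{11}-m_{22}\in t^2\cO,\qquad m_{12}\in t^3\cO,\qquad m_{21}\in t^2\cO .
\]
Let $\beta_{oo'}(m)\in F$ be the coefficient of $t^2$ in $m_{11}/m_{22}$. We can write $m=\mu(1+t^2X)$, where $\mu$ is a unit of $\cO$ and $X=(x_{ij})$ is lower triangular modulo $t$. Then $\beta_{oo'}(m)$ is the residue of $x_{11}-x_{22}$. It follows that $\beta_{oo'}$ is a homomorphism. It is invariant under conjugation by the stabiliser of $(o,o')$ in $P$, since the elements of this stabiliser are lower triangular modulo $t$.

If $m$ fixes the ball of radius $3$ centred at $o$ or at $o'$, then $m_{11}\equiv m_{22}$ modulo $t^3$, and so $\beta_{oo'}(m)=0$. The map $\beta_{oo'}$ is surjective: for $\gamma\in F$, consider $\diag(\lambda,\lambda^{-1})$ with $\lambda=1+\gamma t^2$ if $q$ is odd and $\lambda=1+\gamma t$ if $q$ is even. Conjugating by $P$, we obtain a well-defined surjective homomorphism $\beta_{vw}\colon J_{vw}\to F$ for every arc $(v,w)$.

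Let $g\in G$ and choose elements $m_v\in P$ as in the definition of $G$. For an arc $(v,w)$, we have $m_wm_v^{-1}\in J_{vw}$. By the previous paragraph, $\beta_{vw}(m_wm_v^{-1})$ does not depend on the choices made. Put
\[
z_g(v)=\sum_{w\in T(v)}\beta_{vw}(m_wm_v^{-1}).
\]
This depends only on the restriction of $g$ to the ball of radius $4$ centred at $v$, and it is zero if $g\in P$. Let $(n_v)$ be a family chosen for $h\in G$. Then $(m_vn_{v^g})$ is such a family for $gh$, and
\[
(m_wn_{w^g})(m_vn_{v^g})^{-1}=(m_wm_v^{-1})\cdot m_v(n_{w^g}n_{v^g}^{-1})m_v^{-1}.
\]
Since $m_v$ maps $(v,w)$ to $(v^g,w^g)$, applying $\beta_{vw}$ and summing over $w$ gives~\eqref{Eq:Cocycle}. Thus $z$ is a cocycle.

Let $s\in F^V$. Take $o$ as the root and put $m_o=1$. Once $m_v$ is defined, choose $m_w\in J_{vw}m_v$ for the children $w$ of $v$ so that $\sum_{w\in T(v)}\beta_{vw}(m_wm_v^{-1})=s(v)$. This is possible because the $\beta_{vw}$ are surjective. Define $g\colon V\to V$ by $u^g=u^{m_u}$. If $u$ is within distance $3$ of $v$, then the elements attached to any two consecutive vertices of the path from $v$ to $u$ agree at $u$, and so $u^g=u^{m_v}$. In particular, $g$ is a covering map from $T$ to $T$, and hence an automorphism. It lies in $G$, and $z_g=s$.
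\end{proof}

By Lemmas~\ref{Lem:Split} and~\ref{Lem:Cocycle}, Theorem~\ref{Theo:Criterion} applies to $G$, and the resulting groups satisfy $P\leq H_1\leq H_x\leq G$. Therefore each $H_x$ is locally-$\PSL(2,q)$, is boundary-$2$-transitive and contains $\PSL(2,\KK)$.

\section{Conjugacy and isomorphism}\label{Sec:Simple}
Two elementary facts allow us to finish the proofs. The second is well known (see~\cite[Appendix~A]{Radu}), and we include the short argument.

\begin{lemma}\label{Lem:Conj}
Let $K\leq H$ be closed subgroups of $\Aut(T)$, each of which is normalised by a vertex-transitive group. If $K$ and $H$ are conjugate in $\Aut(T)$, then $K_v=H_v$ for every vertex $v$.
\end{lemma}
\begin{proof}
The order of the group induced by $H_v$ on the ball of radius $r$ centred at $v$ does not depend on $v$, and likewise for $K$. As $K$ and $H$ are conjugate, the two orders are equal. So $K_v$ and $H_v$ induce the same group on every such ball. Since $K_v$ is closed, it is equal to $H_v$.
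\end{proof}

\begin{lemma}\label{Lem:Iso}
Let $S$ and $S'$ be boundary-$2$-transitive subgroups of $\Aut(T)$ preserving each part of the bipartition of $T$. If they are isomorphic as topological groups, then they are conjugate in $\Aut(T)$.
\end{lemma}
\begin{proof}
A compact subgroup of $S$ has finite orbits and reverses no edge, so it fixes a vertex. If $u$ and $v$ are at distance $n\geq 1$, then $|S_v:S_u\cap S_v|=d(d-1)^{n-1}$. Hence $v\mapsto S_v$ is a bijection from $V$ to the set of maximal compact subgroups of $S$, and $u$ and $v$ are adjacent if and only if this index is $d$. The same holds for $S'$. An isomorphism $\varphi\colon S\to S'$ therefore determines $\tau\in\Aut(T)$ with $\varphi(S_v)=S'_{v^\tau}$ for all $v$. Comparing the two sides of $\varphi(S_{v^g})=\varphi(S_v)^{\varphi(g)}$ gives $\varphi(g)=\tau^{-1}g\tau$.
\end{proof}

\noindent\textit{Proof of Theorem~$\ref{Theo:Local}$.}
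In view of Sections~\ref{Sec:Universal} and~\ref{Sec:Projective}, only non-conjugacy remains. Suppose that $x<y$ and that $H_x$ and $H_y$ are conjugate. By Lemma~\ref{Lem:Conj}, they have the same vertex-stabilisers. Since $H_y$ is vertex-transitive, $H_y=H_x$, which contradicts the fact that $H_y$ is core-free in $H_x$.\hfill\qedsymbol

\medskip

\noindent\textit{Proof of Theorem~$\ref{Theo:Simple}$.}
Write $S_x=H_x^{(\infty)}$. By Theorem~\ref{Theo:BM}, $S_x$ is topologically simple and boundary-$2$-transitive, and it clearly preserves each part of the bipartition. Let $x<y$. An open subgroup of finite index in $H_x$ meets $H_y$ in an open subgroup of finite index, and so $S_y\leq S_x$. As $S_x$ is a non-trivial normal subgroup of $H_x$, it is not contained in $H_y$. Hence $S_y<S_x$.

Suppose that $S_x$ and $S_y$ are isomorphic. By Lemma~\ref{Lem:Iso}, they are conjugate. They are normalised by $H_x$ and $H_y$, respectively, so they have the same vertex-stabilisers by Lemma~\ref{Lem:Conj}. The vertex-stabilisers in $S_x$ generate a non-trivial open normal subgroup, which must be $S_x$ itself. Thus $S_x\leq S_y$, a contradiction.

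Finally, in case~(c), the infinite simple group $\PSL(2,\KK)$ lies in every subgroup of finite index in $H_x$, and hence in $S_x$.\hfill\qedsymbol

\end{document}
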